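# Iterated algebraic K-theory detects the stable homotopy groups of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonzero stable homotopy class has nonzero image in some iterate of the algebraic K-theory of the integers. For $p\ge s+3$, a class of $p$-primary Adams–Novikov filtration $s$ is detected after $s$ iterations, starting from $\mathbb Z$ or from a suitable finite field. At these primes this proves Angelini-Knoll's Greek letter conjecture along both towers, at every height. It also solves his problem of detecting the divided $\beta$-family.

## 1. Introduction

Let $K^{(m)}(R)$ be the $m$-fold iterated connective algebraic K-theory of an $\mathbb E_\infty$-ring $R$. A ring spectrum *detects* $x\in\pi_*\mathbb S$ if its unit map sends $x$ to a nonzero class. For an odd prime $p$, let $q$ be a prime power generating $(\mathbb Z/p^2)^\times$.

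Angelini-Knoll [AK, §1] conjectured that if $R$ detects the $n$-th Greek letter family, then $K(R)$ detects the $(n+1)$-st, assuming both families are nonzero in $\pi_*\mathbb S$. He also asked for the entire divided $\beta$-family to be detected in the iterated K-theory of finite fields.

### Previous results

Quillen [Q1, Q2] showed that $K(\mathbb F_q)$ and $K(\mathbb Z)$ detect the $\alpha$-family. Angelini-Knoll [AK] showed that $K(K(\mathbb F_q)^\wedge_p)$ and $K(K(\mathbb Z))$ detect $\beta_k$ for $p\ge5$ and $p\nmid k$. His method works modulo $(p,v_1)$, where the classes $\beta_{pk}$ vanish. To my knowledge this is the strongest previous detection theorem for these towers.

Chromatic heights are better understood. The spectrum $K^{(n)}(\mathbb Z)$ has height exactly $n$ [Y, BSY, CMNN, LMMT]. Following Veen [V] and Fang [F], Zha [Z1, Z2] determined the heights of the torus homotopy fixed points of iterated THH of connective $\mathbb E_\infty$-rings. Height does not imply detection: $ku$ has height one and detects no $\alpha_k$.

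### New results

**Theorem A.** *Let $p$ be a prime, and let $0\le s\le m$ satisfy*
$$p^{m-s}(p-1)\ge m+2 .$$
*Then $K^{(m)}(\mathbb Z)^\wedge_p$ detects every class in $\pi_*\mathbb S$ of $p$-primary Adams–Novikov filtration at most $s$. For $p$ odd and $m\ge1$, so does $K^{(m)}(\mathbb F_q)^\wedge_p$. In particular, one may take $m=s$ when $p\ge s+3$.*

As in [AK], a member of the $n$-th (divided) Greek letter family is a homotopy class represented by the corresponding nonzero class on the $n$-line of the Adams–Novikov spectral sequence.

**Corollary B.** *For $n\ge1$ and $p\ge n+3$, both $K^{(n)}(\mathbb Z)$ and $K^{(n)}(\mathbb F_q)$ detect every member of the $n$-th divided Greek letter family. In particular:*

1. *For $p\ge5$, two iterations detect the entire divided $\beta$-family in $\pi_*\mathbb S$, including every $\beta_k$.*
2. *For $p\ge7$, three iterations detect every $\gamma_k$.*
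3. *The Greek letter conjecture, from the $n$-th family to the $(n+1)$-st, holds for $R=K^{(n)}(\mathbb Z)$ and $R=K^{(n)}(\mathbb F_q)$ whenever $p\ge n+4$.*

The bounds in (1) and (2) are those under which Smith and Toda construct these families; their filtrations are determined in [MRW]. The number of iterations is optimal. Indeed, the $(n-1)$-st iterates are $T(n)$-acyclic [CMNN, LMMT], so they detect only finitely many members of a family defined by the powers of a $v_n$-self map.

**Corollary C.** *The map $\pi_i\mathbb S\to\pi_iK^{(m)}(\mathbb Z)$ is split injective for $i+1\le m-\log_2(m+2)$. For every prime $p$, the spectrum $\mathbb S^\wedge_p$ is a retract of $(\lim_mK^{(m)}(\mathbb Z))^\wedge_p$.*

The limit is taken along the maps $K(R)\to \mathrm{THH}(R)\to R$.

I do not prove the Greek letter conjecture for arbitrary $R$. I also do not know whether the extra iterations required for $p<s+3$ are necessary.

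Everything follows from a theorem about the $n$-fold iterated topological Hochschild homology $T^n\otimes\mathbb F_p$.

**Theorem D.** *Let $X$ be a finite spectrum with cells in dimensions $0,\dots,d$. Let $s\ge0$, $g\ge1$ and $n=s+d+g$, and suppose that*
$$p^{g-1}(p-1)\ge n+1. \tag{1}$$
*Then every $x\in\pi_*X$ of $p$-primary Adams–Novikov filtration at most $s$ has nonzero image in $\pi_*\big(X\wedge(T^n\otimes\mathbb F_p)^{hT^n}\big)$.*

### Method

The starting point is the idea of Zha [Z1], which builds on Hahn–Wilson [HW]. Relative to $MU$, THH is even, and each generator $x$ of $MU_*$ is recorded by a class $\sigma^2x$. Nonvanishing in torus homotopy fixed points then follows from a regular sequence that couples the $v_h$ to the Euler classes of the torus.

We apply this idea to the whole Adams–Novikov resolution at once. Relative THH gives a multiplicative filtration in which $v_h$ has weight $p^h$ (§3). Our regular sequence consists of the $v_h$ multiplied by Dickson invariants (§5). In place of Zha's Wilson spaces we use spaces of finitely supported probability measures (§4).

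If $x$ dies in Theorem D, then modulo weight $k$ it comes from the space of measures on at most $k$ points of the torus. An estimate on the fixed sets of that space (§§6–7) shows that $x$ vanishes modulo a weight that tends to infinity with $k$.

Several other ideas are borrowed. Totalized Whitehead towers are used as in [HRW], and filtered Loday constructions as in [AKS]. The spaces of measures are the barycenter spaces of [BC]. Lemma 5.2 follows the Hopkins–Ravenel proof of chromatic convergence [R].

### Conventions

For a space $Z$ and an $\mathbb E_\infty$-$A$-algebra $A'$, let $Z\otimes_AA'$ be the colimit of the constant $Z$-shaped diagram of $\mathbb E_\infty$-$A$-algebras. We omit $A$ when $A=\mathbb S$. Let $\tilde SZ$ be the cofiber of $\Sigma^\infty_+Z\to\mathbb S$. Equivariant spectra are Borel equivariant.

Put $A^\ell=(MU^{\wedge(\ell+1)})^\wedge_p$. For finite $X$, a class in $\pi_*X$ has $p$-primary filtration at most $s$ exactly when its image in $\pi_*\mathrm{Tot}_s(X\wedge A^\bullet)$ is nonzero.

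A spectrum with two commuting filtrations, of lengths $a$ and $b$, has a *diagonal filtration* of length $a+b-1$. Its graded pieces are direct sums of the bigraded pieces.

## 2. Theorem D implies the other results

Say that an $\mathbb E_\infty$-ring $R$ has *level $n$* if there is a $T^n$-equivariant $\mathbb E_\infty$-map $R\to T^n\otimes\mathbb F_p$, with trivial action on $R$. The target is $p$-complete, so $R^\wedge_p$ then also has level $n$ and maps to $(T^n\otimes\mathbb F_p)^{hT^n}$. We use three facts, which are combined in the same way in [F].

* If $R$ has level $n$, then $K(R)$ has level $n+1$, by the multiplicative trace $K(R)\to(T^1\otimes R)^{hT^1}$ [BGT].
* The ring $\mathbb Z$ has level $1$ [NS, Corollary IV.4.10].
* For $p$ odd, $K(\mathbb F_q)$ has level $2$. By [Q1], $L_{K(1)}K(\mathbb F_q)\simeq L_{K(1)}\mathbb S$, so $K(\mathbb F_q)$ maps to $j_p=\tau_{\ge0}L_{K(1)}\mathbb S$. The main theorem of [DR] gives an equivariant $\mathbb E_\infty$-map $j_p\to\mathrm{THH}(\mathbb Z)^\wedge_p$, with trivial action on $j_p$. Its target maps to $T^2\otimes\mathbb F_p$.

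Thus $K^{(m)}(\mathbb Z)$ and $K^{(m)}(\mathbb F_q)$ have level $m+1$. Theorem A is the case $X=\mathbb S$, $n=m+1$ of Theorem D. Corollary B is the case $m=s$ of Theorem A.

*Proof of Corollary C.* The fiber of $\mathbb S\to\mathrm{Tot}_iMU^{\wedge(\bullet+1)}$ is $(i+1)$-connective. So every nonzero class in $\pi_i(\mathbb S/p^a)$ has filtration at most $i$. Apply Theorem D with $d=1$, $s=i$ and $n=m+1$. It shows that $\pi_i\mathbb S\to\pi_iK^{(m)}(\mathbb Z)$ is injective modulo every prime power. For $i>0$, the finite group $\pi_i\mathbb S$ therefore embeds as a pure subgroup, hence as a summand. For $i=0$, use the map $K^{(m)}(\mathbb Z)\to\mathbb Z$.

Let $J$ be the fiber of $\mathbb S\to\lim_mK^{(m)}(\mathbb Z)$. By Theorem D, $\pi_*(X\wedge J)\to\pi_*X$ is zero for all finite $X$, and hence for all $X$. Take $X$ to be the Brown–Comenetz dual $I\mathbb S$. It follows that $J\to\mathbb S\to II\mathbb S\simeq\prod_p\mathbb S^\wedge_p$ is null. So $\mathbb S\to\mathbb S_p^\wedge$ extends over the limit. ∎

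## 3. A weight filtration from relative THH

Let $A=A^\ell$. Then $\pi_*A$ is polynomial over $\mathbb Z_p$ on generators of positive even degree, with finitely many in each degree. Put
$$\mathfrak m=\ker(\pi_*A\to\mathbb F_p),\qquad V=\mathfrak m/\mathfrak m^2,$$
and set $\mathfrak m^j=\pi_*A$ for $j\le0$.

**Proposition 3.1.** *There is a complete decreasing $\mathbb E_\infty$-filtration $(F^wA)_{w\in\mathbb Z}$, natural in $A$, such that $\pi_*F^wA$ injects into $\pi_*A$ and*
$$\pi_{2i}F^wA=\mathfrak m^{w-i}\cap\pi_{2i}A .$$

In particular, $F^wA=A$ for $w\le0$, and $A/F^1A=\mathbb F_p$. Each $F^wA/F^{w+k}A$ has finite total homotopy.

*Proof.* Let $I$ be the fiber of $A\to\mathbb F_p$. Each point of a space $Z$ gives a nullhomotopy of $I\to A\to Z\otimes_A\mathbb F_p$. Hence this map has a natural extension
$$\sigma\colon\tilde SZ\wedge I\to Z\otimes_A\mathbb F_p .$$
Homology below has coefficients in $\mathbb F_p$.

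*Step 1: finite sets.* The ideal $\mathfrak m$ is generated by a regular sequence. So the Künneth spectral sequence for $\mathbb F_p\wedge_A\mathbb F_p$ has $E^2=\Lambda(\Sigma V)$, with generators given by $\sigma$, and it collapses. The square of a generator has positive even degree and filtration at most one, so it vanishes. Taking tensor powers over $\mathbb F_p$, we find that $\sigma$ induces an isomorphism
$$\Lambda(\Sigma V\otimes\tilde H_0Z)\cong\pi_*(Z\otimes_A\mathbb F_p),$$
natural in the nonempty finite set $Z$.

*Step 2: graphs.* Let $\Theta$ be a finite connected one-dimensional simplicial set. The skeletal spectral sequence for $\Theta\otimes_A\mathbb F_p$ has
$$E^2=\pi_*\Lambda\big(\Sigma V\otimes\tilde H_0(\Theta_\bullet)\big)\cong\Gamma(\Sigma^2V\otimes H_1\Theta).$$
Indeed, the simplicial vector space $\tilde H_0(\Theta_\bullet)$ has homotopy $H_1\Theta$, concentrated in degree one. The bar construction on an exterior algebra has divided power homology.

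This $E^2$-page is even. Thus $\pi_*(\Theta\otimes_A\mathbb F_p)$ is even. It has a natural multiplicative filtration, finite in each degree, with graded pieces $\Gamma^j(\Sigma^2V\otimes H_1\Theta)$. For a circle, this is the calculation used in [HW, Z1].

*Step 3: the filtration.* Put $\Theta^\bullet=\mathrm{sk}_1\Delta^\bullet$ and define
$$C^\bullet=\Theta^\bullet\otimes_A\mathbb F_p,\qquad F^w=\mathrm{Tot}\,\tau_{\ge2w}C^\bullet .$$
This is a complete filtered $\mathbb E_\infty$-ring with a natural map $A\to F^0$.

The dual of $H_1\Theta^\bullet$ is the simplicial vector space of normalized $2$-cocycles on $\Delta^\bullet$, which is the standard model of $K(\mathbb F_p,2)$. So the graded dual of $\Gamma(V\otimes H_1\Theta^\bullet)$ is $\mathrm{Sym}(V^*\otimes K(\mathbb F_p,2))$. This is a double bar construction on a polynomial algebra. Its homotopy is the divided power Hopf algebra on $V^*$, placed in degree two.

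Dualizing, $\Gamma^j(V\otimes H_1\Theta^\bullet)$ has cohomology $\mathrm{Sym}^jV$, concentrated in degree $2j$, with the usual products. Different $j$ contribute to different even degrees. Hence the cohomology ring of $\pi_*C^\bullet$ is $\mathrm{Sym}(\Sigma^2V)$, with $\mathrm{Sym}^j$ in cohomological degree $2j$. Therefore, multiplicatively,
$$\pi_{2i}\,\mathrm{gr}^wF=(\mathrm{Sym}^{w-i}V)_{2i},\qquad\pi_{\rm odd}\,\mathrm{gr}^wF=0 .$$
By completeness, the groups $\pi_*F^w$ are even and form a complete filtration of $\pi_*F^0$ by subgroups.

*Step 4: comparison with $A$.* Let $x\in\mathfrak m$ have degree $2i$. The map $\sigma$ extends its image in $C^\bullet$ over $\Sigma^{2i}\tilde S\Theta^\bullet$, which is levelwise a wedge of $(2i+2)$-spheres. So $x$ maps into $\pi_*F^{i+1}$. Its class in $\mathrm{gr}^{i+1}$ is $\bar x\otimes\iota$, where $\iota$ is the image of $1$ in
$$\pi_0\mathrm{Tot}(\mathbb F_p\wedge\tilde S\Theta^\bullet)=H^2(H_1\Theta^\bullet).$$
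The cosimplicial vector spaces of $0$-chains and of $1$-chains of $\Delta^\bullet$ are acyclic. Thus $\mathrm{Tot}(\mathbb F_p\wedge\Theta^\bullet_+)=0$, and $\iota$ is a generator.

Filter $\pi_{2i}A$ by the subgroups $\mathfrak m^{w-i}\cap\pi_{2i}A$. We have shown that the ring map $\pi_*A\to\pi_*F^0$ is filtered and is an isomorphism on associated graded rings. Both sides are complete in each degree, so it is a filtered isomorphism. ∎

## 4. Probability measures

For a finite complex $Z$ and $k\ge1$, let $M_k(Z)$ be the space of probability measures supported on at most $k$ points. It is topologized as a quotient of $Z^k\times\Delta^{k-1}$. The functor $M_k$ is continuous, so it defines a functor on the $\infty$-category of finite spaces.

**Proposition 4.1.** *Let $(F^wB)_{w\ge0}$ be a filtered $\mathbb E_\infty$-ring with $B=F^0B$ and $B/F^1B\simeq\mathbb F_p$. The canonical map*
$$B\to\tilde SM_k(Z)\wedge B/F^kB$$
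*factors through $B\to Z\otimes_B\mathbb F_p$, naturally in $Z$, as a map of spectra.*

*Proof.* Among functors from finite spaces to spectra, let $\mathcal P$ be the localizing subcategory generated by $Z\mapsto\Sigma^\infty_+Z^j$ for $1\le j\le k$. The functor $G(Z)=\tilde SM_k(Z)\wedge B/F^kB$ vanishes on sets of cardinality $1,\dots,k$, since $M_k$ of such a set is a simplex. By the Yoneda lemma, the mapping spectrum from any object of $\mathcal P$ to $G$ is zero.

Form $Q(Z)=Z\otimes_B\mathbb F_p$ in filtered $\mathbb E_\infty$-rings, with $F^1\mathbb F_p=0$. It suffices to show that the cofiber of $B/F^kB\to Q(Z)/F^kQ(Z)$ lies in $\mathcal P$. We may check this on graded pieces of weight less than $k$.

Put $D=\mathrm{gr}B$, so that $\mathrm{gr}\,Q(Z)=Z\otimes_D\mathbb F_p$. Consider nonnegatively graded $\mathbb E_\infty$-$D$-algebras that agree with $D$ in weight zero. Taking the positive-weight part is conservative, preserves sifted colimits, and has left adjoint $W\mapsto D\wedge\mathrm{Sym}\,W$. So $\mathbb F_p$ is a geometric realization of algebras $D\wedge\mathrm{Sym}\,W$, with $W$ in positive weights. For such an algebra,
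$$Z\otimes_D(D\wedge\mathrm{Sym}\,W)\simeq D\wedge\bigoplus_{j\ge0}(Z^j_+\wedge W^{\wedge j})_{h\Sigma_j}.$$
The term $j=0$ is $D$. In weights less than $k$, the other terms involve only $1\le j<k$, so they lie in $\mathcal P$. Finally, $\mathcal P$ is closed under geometric realizations. ∎

## 5. A regular sequence

From now on, fix the data of Theorem D and write $T=T^n$. For $k\ge1$ and a $T$-spectrum $Z$, define
$$R^\ell=\bigoplus_{w\in\mathbb Z}(F^wA^\ell)^{hT},\qquad E^\ell(Z)=\bigoplus_{w\in\mathbb Z}\big(Z\wedge F^wA^\ell/F^{w+k}A^\ell\big)^{hT}.$$
Here $T$ acts trivially on $A^\ell$, and it will act trivially on $X$.

Then $R^\bullet$ is a cosimplicial $\mathbb E_\infty$-ring and $E^\bullet(Z)$ is a module over it. Let $\tau$ be the class $1$ in weight $-1$. Multiplication by $\tau$ is induced by the maps $F^w\to F^{w-1}$. The module $E^\ell(Z)$ is a cofiber of $\tau^k$, so $\tau^{2k}$ annihilates its homotopy.

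Put $P^\ell=\bigoplus_w\pi_*F^wA^\ell$. The element $\tau$ is a nonzerodivisor in $P^\ell$, and $P^\ell/\tau=\mathrm{Sym}\,V$. Let $t_1,\dots,t_n$ be the Euler classes, in weight zero, of the coordinate characters of $T$. By evenness,
$$\pi_*E^\ell(\mathbb S)=(\pi_*R^\ell)/\tau^k=(P^\ell/\tau^k)[t_1,\dots,t_n].\tag{2}$$

Write the $p$-series of $MU$ as $\sum_lc_lz^l$, and put $v_h=c_{p^h}$. Then $v_0=p$, and $v_1,v_2,\dots$ are part of a system of polynomial generators. By Proposition 3.1,
$$v_h=\tau^{p^h}\tilde v_h,$$
where the classes $\tilde v_h$ reduce to linearly independent elements of $V$.

Define the Dickson invariants $D_r\in\mathbb F_p[t_1,\dots,t_n]$ by
$$\prod_{a\in\mathbb F_p^n}\Big(z-\sum_ia_it_i\Big)=z^{p^n}+\sum_{r=1}^nD_r\,z^{p^{n-r}} .$$
They form a homogeneous system of parameters, so $\mathbb F_p[t_1,\dots,t_n]$ is free over $\mathbb F_p[D_1,\dots,D_n]$. Suppose the $t_i$ are specialized to elements of a field of characteristic $p$ whose $\mathbb F_p$-span has dimension $\rho$. Then the product is a $p^{n-\rho}$-th power, so
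$$D_r(t)\ne0\ \Longrightarrow\ \rho\ge r.\tag{3}$$
Lift the $D_r$ to homogeneous integral polynomials, and set
$$f_h=\tilde v_h\,D_{h+g}\in\pi_*R^0\qquad(0\le h\le s+d).$$

**Lemma 5.1.** *The $\ell+1$ images of $f_h$ in $\pi_*R^\ell$ agree modulo $\tau$. The sequence $f_0,\dots,f_{s+d}$ is regular on $\pi_*E^\ell(\mathbb S)$.*

*Proof.* The images of $v_h$ agree modulo the invariant ideal $(v_0,\dots,v_{h-1})$. In the degree of $v_h$, this ideal lies in $\mathfrak m^2$. So the images of $\tilde v_h$ agree modulo $\tau$. Modulo $\tau$, every image of $t_i$ is the ordinary Chern class in $H^2(BT;\mathbb F_p)$.

The $f_h$ are monomials in disjoint variables of $\mathbb F_p[\tilde v_0,\dots,\tilde v_{s+d},D_1,\dots,D_n]$, and $(\mathrm{Sym}\,V)[t]$ is free over this ring. So they are regular on $(\mathrm{Sym}\,V)[t]$. The module (2) is an iterated extension of $k$ copies of $(\mathrm{Sym}\,V)[t]$. ∎

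Let $\Gamma_h^\ell\to R^\ell\to L_h^\ell$ be the local cohomology cofiber sequence for the ideal $(\tau,f_h)$ [GM]. The $R^\ell$-algebra $L_h^\ell$ is idempotent, and its formation commutes with base change. Mapping spaces between idempotent algebras are empty or contractible. By Lemma 5.1, these sequences therefore assemble into a cofiber sequence of $R^\bullet$-modules.

Write $\Gamma_h$ and $L_h$ for the corresponding functors on $R^\bullet$-modules, and let $L_I$ be the composite of the $L_h$ with $h\in I$. On $E^\ell(Z)$, where $\tau$ is nilpotent, $L_h$ simply inverts $f_h$. There is a cofiber sequence
$$\Gamma_0\cdots\Gamma_{s+d}M\to M\to LM,\qquad LM=\lim_{\emptyset\ne I\subseteq\{0,\dots,s+d\}}L_IM .$$

**Lemma 5.2.** *The map $\pi_*\mathrm{Tot}_sE^\bullet(X)\to\pi_*\mathrm{Tot}_sLE^\bullet(X)$ is injective.*

*Proof.* Put $M=E^\bullet(\mathbb S)$. By regularity and induction, in each cosimplicial degree,
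$$\pi_*\Gamma_0\cdots\Gamma_{h-1}M=\Sigma^{-h}\,\pi_*M/(f_0^\infty,\dots,f_{h-1}^\infty),$$
and this module has no $f_h$-torsion. So $\Gamma_0\cdots\Gamma_hM\to\Gamma_0\cdots\Gamma_{h-1}M$ is zero on homotopy in each cosimplicial degree.

The Tot tower and the cells of $X$ give $\mathrm{Tot}_s(X\wedge-)$ a natural diagonal filtration of length $s+d+1$. Its graded pieces are sums of shifts of retracts of the cosimplicial terms. Each of our $s+d+1$ maps therefore raises this filtration on homotopy groups. Their composite is zero on homotopy, which proves the lemma. ∎

## 6. Euler classes of finite subgroups

For $0\le h\le s+d$, put $r=h+g\le n$ and define
$$a_h(j)=\sum_{\rho=r}^{j}p^{\,\rho-g\lceil\rho/r\rceil}.$$
The sum is zero for $j<r$. Summing geometric series gives
$$\sum_{j\ge0}\frac{a_h(j)}{p^j}=\frac p{p-1}\sum_{\rho\ge r}p^{-g\lceil\rho/r\rceil}=\frac1{p^{g-1}(p-1)}\Big(1+\frac r{p^g-1}\Big)<\frac2{n+1}.\tag{4}$$
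The inequality follows from (1), which also gives $p^g-1>n$. This is the only use of (1).

**Lemma 6.1.** *Let $\mathcal O$ be a complete discrete valuation ring of residue characteristic $p$, with real-valued valuation $\nu$. Let $F$ be a formal group law over $\mathcal O$ whose coefficients in each degree $l\ge2$ have valuation at least $l$. Suppose that its $p$-series $\sum c_lz^l$ satisfies*
$$\nu(c_l)\ge l\quad(l\ge1),\qquad\nu(c_{p^h})=p^h .$$
*Let $e\colon\mathbb Z^n\to(\mathcal O,+_F)$ be a homomorphism whose image in the residue field has order at least $p^{h+g}$. Then every subgroup of index $p^j$ in $\mathbb Z^n$ contains some $\chi$ with $\nu(e(\chi))\le a_h(j)$.*

*Proof.* The series $F$ converges on all of $\mathcal O\times\mathcal O$. The ideals $\mathcal O_{\ge\lambda}$ and $\mathcal O_{>\lambda}$ are subgroups for $+_F$. On their quotient, $+_F$ is ordinary addition.

Define
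$$\lambda_0=0,\qquad\lambda_{i+1}=\min_l\big(\nu(c_l)+l\lambda_i\big),\qquad\delta_i=\lambda_{i+1}-\lambda_i>0 .$$
Choose $\varpi_i\in\mathcal O$ of valuation $\lambda_i$. The reduction $\varphi_i$ of $[p](\varpi_iz)/\varpi_{i+1}$ is a nonzero polynomial. It is additive, because each rescaled law $F(\varpi_iy,\varpi_iz)/\varpi_i$ reduces to $y+z$. Let $p^{b_i}$ and $p^{u_i}$ be its lowest and highest degrees. Its kernel has order at most $p^{u_i-b_i}$.

Put $b_{-1}=h$. The hypotheses give $u_0\le h$ and $\delta_0\le p^h$. For $l>p^{b_i}$,
$$\nu(c_l)+l\lambda_{i+1}\ge\lambda_{i+1}+l\delta_i>\lambda_{i+1}+p^{b_i}\delta_i=\nu(c_{p^{b_i}})+p^{b_i}\lambda_{i+1}\ge\lambda_{i+2}.$$
Hence $u_{i+1}\le b_i$ and $\delta_{i+1}\le p^{b_i}\delta_i$. Put $\rho_i=\sum_{l=-1}^{i-1}(b_l+g)$. Then
$$r=\rho_0<\rho_1<\cdots,\qquad\rho_i\le(i+1)r,\qquad\delta_i\le p^{\rho_i-g(i+1)}\le p^{\rho_i-g\lceil\rho_i/r\rceil}.\tag{5}$$

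Let $G_i$ be the image of $e(\mathbb Z^n)\cap\mathcal O_{\ge\lambda_i}$ in $\mathcal O_{\ge\lambda_i}/\mathcal O_{>\lambda_i}$. The polynomial $\varphi_i$ maps $G_i$ into $G_{i+1}$, with kernel of order at most $p^{b_{i-1}-b_i}$. Since $|G_0|\ge p^{h+g}$, induction gives $|G_i|\ge p^{b_{i-1}+g}$. So the image of $e$ in $\mathcal O/\mathcal O_{>\lambda_i}$ has order at least $p^{\rho_i}$.

Take the least $i$ with $\rho_i>j$. A subgroup of index $p^j$ cannot map into $\mathcal O_{>\lambda_i}$. By (5), $\lambda_i=\delta_0+\dots+\delta_{i-1}\le a_h(j)$. ∎

To pass from valuations to ideals, we use two results of commutative algebra.

* In a Noetherian domain, an element is integral over an ideal $\mathfrak b$ if it lies in $\mathfrak b\mathcal O$ for every discrete valuation ring $\mathcal O$ between the domain and its fraction field [HS, §6.8].
* (Briançon–Skoda, in the form proved in [LS].) If $\mathfrak b$ is generated by $n+1$ elements of a regular ring, then $\overline{\mathfrak b^{\,b+n}}\subseteq\mathfrak b^{\,b}$ for all $b\ge1$.

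For a finite subgroup $H\subset T$, let $\mathfrak e_H\subset\pi_*R^0$ be the ideal generated by the Euler classes of a basis of the characters of $T/H$.

**Lemma 6.2.** *If $|H|=p^j$ and $b\ge1$, then*
$$\tau^{\lceil(b+n)a_h(j)\rceil}\in\mathfrak e_H^{\,b}\quad\text{in the ring}\quad\big((\pi_*R^0)/\tau^{2k}\big)[f_h^{-1}].$$

*Proof.* Choose polynomial generators $x_i\in\pi_{2i}A^0$, for $i\ge1$, that include $v_1,v_2,\dots$, and put $x_0=p$. Proposition 3.1 gives
$$P^0=\mathbb Z_p[\tau,y_0,y_1,\dots]/(\tau y_0-p),\qquad x_i=\tau^{i+1}y_i .$$
Every element of $\mathfrak m$ of degree $2l-2$ is divisible by $\tau^l$ in $P^0$. This applies to $c_l$. For $l\ge2$, it also applies to the degree $l$ coefficients of the formal group law and of the Euler classes.

Let $P'\subset P^0$ be the $\mathbb Z_p$-subalgebra generated by $\tau$ and the $y_i$ with $i\le\max(2k,p^h)$. Then $Q=P'[t_1,\dots,t_n][f_h^{-1}]$ is a regular Noetherian domain. Let $\mathfrak b\subset Q$ be generated by $\tau^{2k}$ and the $n$ generators of $\mathfrak e_H$, truncated below degree $2k$ in the $t_i$.

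Let $\mathcal O\supset Q$ be a discrete valuation ring. If $\tau$ is a unit in $\mathcal O$, then $\mathfrak b\mathcal O=\mathcal O$. Otherwise, complete $\mathcal O$, normalize $\nu(\tau)=1$, and extend $P'\to\mathcal O$ to $P^0$ by sending the remaining variables to zero.

Both $\tilde v_h$ and $D_{h+g}(t)$ are units in $\mathcal O$. By (3), Lemma 6.1 applies to the homomorphism sending a character to its Euler class. The characters of $T/H$ form a subgroup of index $p^j$, so $\nu(\mathfrak b)\le a_h(j)$.

Thus $\tau^{\lceil(b+n)a_h(j)\rceil}$ is integral over $\mathfrak b^{\,b+n}$, and so lies in $\mathfrak b^{\,b}$. Now reduce modulo $\tau^{2k}$, using (2) with $2k$ in place of $k$. ∎

## 7. The main estimate

**Proposition 7.1.** *There is a constant $\theta<1$ such that, for all sufficiently large $k$, some power $\tau^N$ with $N\le\theta k$ annihilates*
$$\pi_*\mathrm{Tot}_sLE^\bullet\big(X\wedge M_k(T)_+\big).$$

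*Proof.* Put $Y=M_k(T)$.

*Step 1: cells.* A measure in $Y$ is determined by its Fourier coefficients at the characters in $\{0,\dots,2k-1\}^n$, by polynomial interpolation on $2k$ points. These coefficients embed $Y$ as a compact semialgebraic invariant subset of a representation of $T$. Every such set has a finite $T$-CW structure [PS].

The isotropy group of a measure acts freely on its support, so it has order at most $k$. Say that a cell has *type $H$* if $H$ is the Sylow $p$-subgroup of its isotropy group. An $H$-invariant measure is a convex combination of uniform measures on at most $k/|H|$ cosets of $H$. Hence
$$\dim Y^H<(n+1)k/|H| ,$$
and the same bound holds for the dimension $c$ of a cell $T/H'\times D^c$ of type $H$.

*Step 2: blocks.* Fix an integer $b\ge1$, to be chosen in Step 3. A *block* consists of all cells whose types have a given order $p^j$ and whose dimensions lie in a given interval $[2ba,2b(a+1))$. Order the nonempty blocks first by decreasing $j$ and then by increasing $a$.

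A cell attaches only to cells of smaller dimension whose isotropy contains its own. So adding the blocks in order gives subcomplexes
$$\emptyset=Y_0\subset Y_1\subset\dots\subset Y_\mu=Y .$$
For the same reason, $Y_i/Y_{i-1}$ is a wedge of pointed $T/H$-complexes $Z_H$. Here $H$ runs over subgroups of the given order $p^j$, and all cells of $Z_H$ other than the basepoint have type $H$.

Let $W$ be a sum of $b$ characters of $T/H$. After $p$-localization, the Borel $T/H$-spectrum $\Sigma^\infty Z_H$ is built from free cells of dimension less than $2b(a+1)$. This holds because $T/H\to T/H'$ is a $p$-local equivalence when $p\nmid[H':H]$. On the other hand, $\Sigma^\infty Z_H\wedge S^W$ is $2b(a+1)$-connective. So the map $Z_H\to Z_H\wedge S^W$ is stably, $p$-locally and equivariantly null.

By the Thom isomorphism, $\mathfrak e_H^{\,b}$ therefore annihilates $\pi_*E^\ell(X\wedge Z_H)$. Define the *$h$-cost* of the $i$-th block to be
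$$\epsilon_h(i)=\lceil(b+n)a_h(j)\rceil .$$
Lemma 6.2 gives
$$\tau^{\epsilon_h(i)}\,\pi_*L_IE^\ell(X\wedge Y_i/Y_{i-1})=0\qquad\text{whenever }h\in I.\tag{6}$$

*Step 3: total cost.* For each $j$ with $p^j\le k$, there are at most $\frac{(n+1)k}{2bp^j}+1$ blocks. By (4), $a_h(j)/p^j\to0$, so $\sum_{p^j\le k}(a_h(j)+1)=o(k)$. Thus
$$\sum_i\epsilon_h(i)\le\Big(\frac{b+n}b\cdot\frac{n+1}2\sum_j\frac{a_h(j)}{p^j}+\frac{n+1}b\Big)k+o(k).$$
By (4), we can fix $b$, independently of $k$, so that the coefficient of $k$ is less than $1$ for every $h$.

Put $C=\max_h\sum_i\epsilon_h(i)$ and $\epsilon=1+\max_{h,i}\epsilon_h(i)$. Then, for some constant $\theta_0<1$,
$$C\le\theta_0k+o(k),\qquad\epsilon=o(k).$$

*Step 4: gluing.* We must pass to the limit over $\ell$ and $I$ without multiplying $C$ by a constant. Put $\omega=\lceil\sqrt{\epsilon k}\,\rceil$ and $U=\lfloor C/\omega\rfloor+1$.

Set $\phi_h(0)=0$. For $1\le u\le U$, let $\phi_h(u)$ be the largest $i\le\mu$ such that the first $i$ blocks have total $h$-cost at most $u\omega$. Then $\phi_h(U)=\mu$. The blocks with indices in $(\phi_h(u-1),\phi_h(u)]$ have total $h$-cost at most $\omega+\epsilon$.

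Put $\phi_I=\max_{h\in I}\phi_h$. This increases with both $I$ and $u$. So the spectra
$$L_IE^\ell\big(X\wedge(Y_{\phi_I(u)})_+\big),\qquad0\le u\le U,$$
form a filtration of length $U$ of the diagram $(\ell,I)\mapsto L_IE^\ell(X\wedge Y_+)$.

Given $I$ and $u$, choose $h\in I$ with $\phi_h(u)=\phi_I(u)$. Then
$$(\phi_I(u-1),\phi_I(u)]\subseteq(\phi_h(u-1),\phi_h(u)].$$
By (6), $\tau^{\omega+\epsilon}$ annihilates the homotopy of every graded piece, at every $(\ell,I)$.

The functor $\mathrm{Tot}_s\lim_I$ has a natural filtration of length $2s+d+1$, obtained from the cosimplicial degree and from $|I|$. Its graded pieces are finite sums of shifts of retracts of values of the diagram. Combining this with the filtration by $u$ gives a diagonal filtration of $\mathrm{Tot}_sLE^\bullet(X\wedge Y_+)$ of length $U+2s+d$. It is compatible with $\tau$, and $\tau^{\omega+\epsilon}$ annihilates the homotopy of each graded piece. We may therefore take
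$$N=(\omega+\epsilon)(U+2s+d).$$
Since $\epsilon=o(\omega)$ and $\omega=o(k)$, we have $N\le C+o(k)$. Any $\theta$ with $\theta_0<\theta<1$ works. ∎

## 8. Proof of Theorem D

Suppose that $x\in\pi_*X$ maps to zero in $\pi_*\big(X\wedge(T\otimes\mathbb F_p)^{hT}\big)$. Put $B=\mathrm{Tot}_sA^\bullet$ and $F^wB=\mathrm{Tot}_sF^wA^\bullet$, so that $B/F^1B=\mathbb F_p$. We must show that $x$ maps to zero in $\pi_*(X\wedge B)$.

Let $k$ be large, and put $Y=M_k(T)$. Apply Proposition 4.1 to $Z=T$ with its translation action. It gives an equivariant factorization of the canonical map:
$$\mathbb S\to T\otimes\mathbb F_p\to T\otimes_B\mathbb F_p\to\tilde SY\wedge B/F^kB .$$
So $x$ maps to zero in $\pi_*(X\wedge\tilde SY\wedge B/F^kB)^{hT}$.

Let $x_k$ be the image of $x$ in $\pi_*(X\wedge B/F^kB)^{hT}$. This group is the weight zero summand of $\pi_*\mathrm{Tot}_sE^\bullet(X)$. By the cofiber sequence defining $\tilde SY$, the class $x_k$ lifts to $\pi_*\mathrm{Tot}_sE^\bullet(X\wedge Y_+)$.

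By Proposition 7.1, $\tau^Nx_k$ maps to zero in $\pi_*\mathrm{Tot}_sLE^\bullet(X)$ for some $N\le\theta k$. By Lemma 5.2, $\tau^Nx_k=0$.

The class $\tau^Nx_k$ is the image of $x$ in the weight $-N$ summand, which is $\pi_*(X\wedge B/F^{k-N}B)^{hT}$. Forgetting the $T$-action, we conclude that $x$ maps to zero in $\pi_*(X\wedge B/F^{k-N}B)$.

Finally, $k-N\ge(1-\theta)k$ tends to infinity with $k$. The filtration of $B$ is complete and the groups $\pi_i(X\wedge B/F^wB)$ are finite, so
$$\pi_i(X\wedge B)=\lim_w\pi_i(X\wedge B/F^wB).$$
Hence $x$ maps to zero in $\pi_*(X\wedge B)=\pi_*\mathrm{Tot}_s(X\wedge A^\bullet)$. ∎
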